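\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times,natbib,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\md}{\mathsf{d}}
\newcommand{\EE}{\operatorname{E}}
\newcommand{\PP}{\operatorname{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\field}{\mathscr{F}}
\newcommand{\pitil}{\widetilde{\pi}}
\newcommand{\Otil}{\widetilde{\mathcal{O}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}

\title{An Accelerated Discrete Bouncy Particle Sampler}
\author{Claude}
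\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Metropolis step makes a sampler exact for any target that can be evaluated point-wise, but each rejection destroys the momentum that makes non-reversible dynamics fast. Piecewise-deterministic samplers never reject, but their usual implementation is exact only when it is given valid bounds on the event rate.

We construct a discrete bouncy sampler that avoids both difficulties. It leaves the target exactly invariant for every positive density, every surrogate gradient and every tuning. It runs a delayed-rejection chain on a very fine grid and skips along that grid by bisection, so that a rejection probability $\eta$ costs only $\mathrm{polylog}(d/\eta)$ evaluations. For a convex potential, smooth or not, with Poincar\'e constant $C_P$, we prove that it mixes from a warm start in $\Otil(1+\sqrt{C_P}/h)$ evaluations, where $h$ is determined by the typical change of the gradient over a Gaussian step. With a Lipschitz gradient and condition number $\kappa$, this is $\Otil(\sqrt\kappa\,d^{1/4})$, the square root of the optimal bound for the Metropolis-adjusted Langevin algorithm, and no regularity of the Hessian is needed. For H\"older gradients of every exponent, including Lipschitz potentials, it is the square root of the bound known for the proximal sampler. For $\ell_1$-penalized posteriors it is $\Otil(\sqrt\kappa\,d^{1/3})$.
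\end{abstract}

\section{Introduction}

Non-reversible Markov chain Monte Carlo methods aim to replace diffusive exploration of a density $\pi\propto e^{-U}$ by ballistic exploration. At best, this reduces the number of steps to its square root \citep{dhn,eberle}. The Bouncy Particle Sampler \citep{bps} attains such a speed-up in the condition number on log-concave targets \citep{luwang}. It is usually simulated by thinning, which gives the wrong invariant distribution if the supplied bound on the event rate fails. To remove the need for bounds, \citet{dbps} introduced the Discrete Bouncy Particle Sampler, which uses only point-wise evaluations and remains exact even if the gradient is replaced by an arbitrary vector field; see also \citet{vanetti}, \citet{bertazzi} and \citet{chevallier}. The price is that a bounce can be rejected, and the particle then turns back. The scaling limit of \citet{dbps}, for an isotropic Gaussian target in dimension $d$, suggests a cost of order $d$. The question behind this line of work is whether a sampler with black-box exactness can be as fast as the best rejection-free dynamics on general targets.

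Suppose first that $U$ is strongly convex with a Lipschitz gradient and condition number $\kappa$, and that a warm start is available. The Metropolis-adjusted Langevin algorithm needs $\Otil(\kappa\sqrt d)$ evaluations, and this is sharp \citep{wu}. \citet{bourabeeA,bourabeeB} proves bounds of order $\sqrt\kappa$ for Metropolis-adjusted kinetic Langevin and Hamiltonian Monte Carlo. These bounds require a Lipschitz Hessian and depend on its Lipschitz constant. The second paper also shows that, without this assumption, randomized Hamiltonian Monte Carlo with a prescribed step size can cost $\kappa^{2/3}$. \citet{pbps} and \citet{yuan} obtain $\Otil(\sqrt\kappa\,d^{1/4})$ from a Lipschitz gradient alone. Their implementations truncate the event rate and use approximate conditional draws, so they do not preserve $\pi$, and the control of their bias rests on the assumed smoothness. Less is known for rougher potentials. If $\nabla U$ is H\"older with exponent $\theta\in[0,1)$ and constant $L$, the best high-accuracy bound that we know is the diffusive one, $\Otil(C_PL^{2/(1+\theta)}d^{\theta/(1+\theta)})$, where $C_P$ is the Poincar\'e constant \citep{fan,fors}.

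This article presents a sampler that is exact in the same unconditional sense as the Discrete Bouncy Particle Sampler (Proposition \ref{prop.exact}) and that achieves the square-root speed-up with no global smoothness assumption (Theorem \ref{thm.main}). Its cost is $\Otil(\sqrt\kappa\,d^{1/4})$ under a Lipschitz gradient; we know of no other Metropolis-adjusted chain with this guarantee. In the H\"older case its cost is $\Otil(C_P^{1/2}L^{1/(1+\theta)}d^{\theta/(2+2\theta)})$, which improves on the bounds that we know for any algorithm, exact or not. The theorem involves only the typical variation of the gradient, so it also covers targets whose gradient is discontinuous or grows quickly.

The outer structure of the algorithm is due to \citet{pbps} and \citet{yuan}. It reflects the auxiliary variable of the proximal sampler \citep{lee} and then moves the position through a half-turn of a harmonic flow with bounces \citep{boomerang}, built from the gradient at a random reference point. Those papers also identify the role of the covariance deficit that appears in \eqref{eq.defect} below. We add three ingredients. The first is a way of thinning a discrete bouncy chain whose probabilities telescope, so that they can be computed exactly from a few values of $U$ (Section \ref{sec.skip}). The second is a bound on the variance of the gradient that uses convexity in place of smoothness (Lemma \ref{lem.var}). The third is a short proof of acceleration that never differentiates $U$ (Appendix \ref{app.main}).

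Throughout, $U:\bR^d\to\bR$ is measurable and $\field:\bR^d\to\bR^d$ is a measurable vector field, intended to be $\nabla U$. An \emph{evaluation} is one call to $U$ or to $\field$. The constant $C_P$ is the smallest one with $\Var_\pi(f)\le C_P\,\pi(|\nabla f|^2)$ for all locally Lipschitz $f$; it is finite for log-concave $\pi$. If $U$ is strongly convex with an $L$-Lipschitz gradient then $LC_P\le\kappa$. We write $\mu(f;A)=\int_A f\,\md\mu$ and $\varpi=3.14\ldots$. The letters $c,C$ denote universal positive constants that may change from line to line, and $\Otil$ hides powers of logarithms of the problem parameters, the warmness and the inverse accuracy.

\section{The accelerated sampler}

\subsection{Algorithm description}
\label{sec.algo}

The tuning parameters are a scale $h>0$, a refreshment probability $q\in(0,1)$, and two positive integers $p$ and $N$. Let $X\sim\pi$ and $Y=X+hZ$, with $Z$ an independent standard Gaussian vector. The conditional law of $X$ given $Y=y$, and a Gaussian approximation to it, are
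\[
\nu_y(\md x)\propto\exp\{-U(x)-|x-y|^2/(2h^2)\}\,\md x,
\qquad
\gamma_y=\mathsf N\{y-h^2\field(y),\,h^2I_d\}.
\]
Their ratio $r_y=\md\nu_y/\md\gamma_y$ is proportional to $\exp\{-U(x)+\bra{\field(y),x}\}$. One iteration from $x$ draws $y\sim\mathsf N(x,h^2I_d)$, performs one of the following updates with probability $1/2$ each, and discards $y$.
\begin{enumerate}
\item \textsc{Independence Update}: draw $x'\sim\gamma_y$ and move to it with probability $1\wedge r_y(x')/r_y(x)$.
\item \textsc{Trajectory}: draw $K$ with $\PP(K=k)=q(1-q)^k$, $k\ge0$. Repeat $K$ times: update $x$ by a \textsc{Half-Turn} given $y$, and then replace $y$ by $2x-y$.
\end{enumerate}
We write $\mathsf P$ for the resulting kernel. The Half-Turn, defined next, is reversible for $\nu_y$ and approximately reflects $x$ through the mean of $\nu_y$. Alternating the two reflections carries the displacement $x-y$ forward as a momentum.

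\subsection{Bounce dynamics on a fine grid}
\label{sec.fine}

Given $y$, draw a fresh reference point $\xi\sim\gamma_y$, and set $F=\field(\xi)$ and $x_\star=y-h^2F$. For $z=(\bar z,z^0)\in\bR^d\times\bR$, define
\[
W(z)=U(x_\star+h\bar z)-h\bra{F,\bar z}+z^0,
\qquad
g(z)=\big(h\{\field(x_\star+h\bar z)-F\},\,1\big).
\]
The extra coordinate $z^0$ ensures that $|g|\ge1$, so that a bounce changes the first $d$ components of the velocity only slightly. A state is a pair $s=(z,v)\in\bR^{d+1}\times\bR^{d+1}$, and $W(s)$ means $W(z)$. With $\Gamma$ the standard Gaussian law of $s$, the extended target is $\pitil\propto e^{-W}\Gamma$. Under $\pitil$, the variables $x_\star+h\bar z\sim\nu_y$, $z^0\sim\mathsf N(-1,1)$ and $v\sim\mathsf N(0,I_{d+1})$ are independent.

For $\tau=\varpi/N$, define a rotation, a reflection and a flip by
\begin{gather*}
O(z,v)=(z\cos\tau+v\sin\tau,\ v\cos\tau-z\sin\tau),\\
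R(z,v)=\Big(z,\ v-2\frac{\bra{v,g(z)}}{|g(z)|^2}g(z)\Big),\qquad \sigma(z,v)=(z,-v),
\end{gather*}
and put $\Delta(s)=W(Os)-W(s)$. The \emph{fine chain} moves from $s$ to $Os$, $Rs$ or $\sigma s$ with respective probabilities
\[
\alpha(s)=1\wedge e^{-\Delta(s)},\qquad
\beta_\sB(s)=\{1-\alpha(s)\}\wedge\{1-\alpha(\sigma Rs)\},\qquad
\beta_\sF(s)=1-\alpha(s)-\beta_\sB(s).
\]
This is the delayed-rejection scheme \citep{tierney} of the Discrete Bouncy Particle Sampler, with a rotation in place of a straight step and with the bounce made at the current position, as in \citet{vanetti}. We would like to take $N$ steps of it. Flips are rare only when $N$ is large, so we cannot afford to visit every step.

\subsection{Skipping by bisection}
\label{sec.skip}

Set $\lambda=p/N$, and call $s$ \emph{tame} if $|\Delta(s)|\le\lambda$. Split $\alpha$ into a \emph{quiet} part and a remainder,
\begin{equation}\label{eq.split}
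\beta_\sQ(s)=\exp[-\{\lambda+\Delta(s)\}/2],\qquad \beta_\sM(s)=\alpha(s)-\beta_\sQ(s).
\end{equation}
At a tame state, $\beta_\sM\ge0$ and $0\le1-\beta_\sQ\le\lambda$. Ordinary thinning \citep{lewis} would use a constant in place of $\beta_\sQ$, and would be wrong if the bound failed at a step that was skipped. The choice \eqref{eq.split} telescopes. For every $U$,
\begin{equation}\label{eq.telescope}
\prod_{j<i}\beta_\sQ(O^js)=e^{-\Lambda_i},\qquad \Lambda_i=\{i\lambda+W(O^is)-W(s)\}/2,
\end{equation}
and $O^i$ is available in closed form.

A \emph{path} $\Xi=(s_0;a_1,\dots,a_N)$ consists of an initial state and labels $a_j\in\{\sQ,\sM,\sB\}$. Its states are $s_j=Rs_{j-1}$ if $a_j=\sB$, and $s_j=Os_{j-1}$ otherwise. A step labelled $\sM$ or $\sB$ is an \emph{event}. The Half-Turn from $x$ draws $z^0$ and $v$ from their laws under $\pitil$, sets $\bar z=(x-x_\star)/h$, and builds a path from this state. If the current state is $s$ and $k\ge1$ steps remain, it proceeds as follows.
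\begin{enumerate}
\item \textsc{Search}: draw a standard exponential variable $H$. If $H\ge\Lambda_k$, put $l=k$. Otherwise start from $(l,u)=(0,k)$ and, while $u>l+1$, let $i=\lfloor(l+u)/2\rfloor$ and set $l=i$ if $\Lambda_i\le H$, or $u=i$ if not. The inspected indices, including $0$ and $k$, form a set $\mathcal I(k,l)$ that depends only on $k$ and the outcome $l$. Abort unless $i\mapsto\Lambda_i$ is non-decreasing on $\mathcal I(k,l)$. Record $l$ labels $\sQ$.
\item \textsc{Event}: if $l<k$, let $s'=O^ls$, and abort unless $s'$ is tame. Record the label $a\in\{\sM,\sB\}$ with probability $\beta_a(s')/\{1-\beta_\sQ(s')\}$, and abort with the remaining probability. Abort also if there have been more than $4p$ events. Otherwise take the step and, if any steps remain, return to the Search.
\end{enumerate}
Call a path \emph{certified} if it has at most $4p$ events, each event starts from a tame state, and each search determined by its labels passes the monotonicity test. This is a deterministic property of the path. The Half-Turn ends with the following step.
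\begin{enumerate}
\item[3.] \textsc{Reversal Check}: if there was no abort and the reversed path $\Xi^\dagger=(\sigma s_N;a_N,\dots,a_1)$ is also certified, return $x_\star+h\bar z_N$. Otherwise \emph{reject} and return $x$.
\end{enumerate}
Checks of this kind are familiar from slice sampling and from sampling on manifolds \citep{neal,zappa}. The next result needs no convexity, no continuity, and no relation between $\field$ and $U$.

\begin{proposition}\label{prop.exact}
For every $U$, $\field$, $h$, $q$, $p$ and $N$, the Half-Turn is reversible for $\nu_y$ and uses at most $Cp\log(2N)$ evaluations. The kernel $\mathsf P$ is $\pi$-reversible and $\pi$-irreducible.
\end{proposition}

In particular, ergodic averages converge to their expectations under $\pi$ from almost every starting point. An incorrect bound $\lambda$ can slow the chain, but it cannot bias it.

\section{Algorithm tuning and accelerated mixing}

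\subsection{Accuracy of the Half-Turn}

Our efficiency results, which are proved in the appendices, use two assumptions. In the second, $c_0>0$ is a small universal constant.
\begin{description}
\item[A1] The function $U$ is convex, and $\field(x)$, written $\nabla U(x)$, is a subgradient of $U$ at $x$.
\item[A2] The parameters satisfy $h\,\omega_p(h)\le c_0/\sqrt p$, where
\[
\omega_p(h)=\big\{\EE|\nabla U(X+hZ)-\nabla U(X)|^p\big\}^{1/p},\qquad X\sim\pi,\quad Z\sim\mathsf N(0,I_d)\ \text{independent}.
\]
\end{description}
The integer $p$ will be logarithmic in the problem parameters. Let $m_y$ and $\Sigma_y$ be the mean and covariance of $\nu_y$. Under A1 we have $\Sigma_y\preceq h^2I_d$.

\begin{proposition}\label{prop.half}
There is a universal constant $C_0$ with the following property. Let A1 and A2 hold with $p\ge C_0\log(2d)$, and let $N=\lceil e^{p/100}\rceil$. For all $y$ outside a set of probability at most $e^{-p}$ under the law of $Y$, the Half-Turn from $X\sim\nu_y$ is rejected with probability at most $Ce^{-p/300}$. For the same $y$ and every unit vector $\zeta$, its output $X'$ satisfies
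\begin{equation}\label{eq.defect}
h^{-2}\EE\bra{\zeta,X+X'-2m_y}^2\le Cp^2\big(1-h^{-2}\bra{\zeta,\Sigma_y\zeta}\big)+Ce^{-p/600}.
\end{equation}
\end{proposition}

Thus $\mathcal O(p^2)$ evaluations buy a rejection probability that is exponentially small in $p$. Inequality \eqref{eq.defect} says that the Half-Turn is closest to an exact reflection in the directions in which $U$ has little curvature. These are the directions in which momentum must survive longest.

\subsection{Mixing time}

\begin{theorem}\label{thm.main}
There are universal constants $c_0,C_0,C$ such that the following holds. Let $M\ge1$ and $\epsilon\in(0,1)$. Assume A1, and let $h>0$ and the integers
\[
n\ge2+C_P/h^2,\qquad p\ge C_0\log(2dnM/\epsilon)
\]
be such that A2 holds. Take $q=1/(2\sqrt n)$ and $N=\lceil e^{p/100}\rceil$. Then, for every initial law $\mu_0$ with $\|\md\mu_0/\md\pi\|_{L^2(\pi)}\le M$,
\[
\|\mu_0\mathsf P^t-\pi\|_{\mathrm{TV}}\le\epsilon\qquad\text{for all }t\ge Cp^2\log(2M/\epsilon).
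\]
Each iteration uses at most $Cp^2\sqrt n$ evaluations in expectation. With the smallest admissible $n$, the total expected cost is therefore $\mathcal O\{p^5(1+\sqrt{C_P}/h)\}$.
\end{theorem}

For comparison, the proximal sampler at scale $h$ has a relaxation time of order $1+C_P/h^2$ in the worst case, even when it is given exact draws from $\nu_y$ \citep{ccsw}. The theorem gives the square root of this number, and counts every evaluation.

\section{Examples}

\begin{corollary}\label{cor}
Assume A1. With suitable tuning, the sampler reaches total variation error $\epsilon$ from a start as in Theorem \ref{thm.main} with the following expected numbers of evaluations.
\begin{enumerate}
\item[(i)] If $|\nabla U(x)-\nabla U(x')|\le L|x-x'|^\theta$ for some $\theta\in[0,1]$, the cost is
\[
\Otil\big(1+C_P^{1/2}L^{1/(1+\theta)}d^{\theta/(2+2\theta)}\big).
\]
\item[(ii)] If $U(x)=U_0(x)+b\|x\|_1$, where $U_0$ is convex with an $L$-Lipschitz gradient and $0\le b\le\sqrt L$, the cost is $\Otil\{1+(LC_P)^{1/2}d^{1/3}\}$.
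\item[(iii)] If $U(x)=(\sum_ix_i^2/\varsigma_i^2)^2/4$ with $1\le\varsigma_i\le\varsigma$, the cost is $\Otil(\varsigma\,d^{1/4})$.
\end{enumerate}
\end{corollary}

At $\theta=1$, part (i) gives $\Otil(\sqrt\kappa\,d^{1/4})$. At $\theta=0$ it gives $\Otil(1+L\sqrt{C_P})$, with only logarithmic dependence on the dimension. Part (ii) covers the Bayesian lasso. Here a worst-case bound on the jumps of the gradient would give $d^{1/2}$, and the gain arises because few coordinates change sign in one step. The method of \citet{liu} costs $\Otil(\kappa\sqrt d)$ on such targets and needs exact Gaussian-tilted draws for the penalty, whereas our sampler treats $U$ as a black box. Part (iii) is the light-tailed test case of \citet{dbps}. Its gradient is not H\"older for any exponent.

\section{Discussion}

Black-box exactness and ballistic mixing are compatible, at a polylogarithmic cost, and neither requires a smooth potential. The device of Section \ref{sec.skip} is not tied to rotations. Its proof of correctness uses only that $O$, $R$ and $\sigma$ preserve a reference measure and satisfy the reversal identities of Appendix \ref{app.exact}, so it also applies to straight-line motion.

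The result has limits. It assumes a warm start and a finite potential, and the tuning needs an upper bound on $C_P$ and a scale satisfying A2. We have not optimized the constants or the power of $p$, and we report no simulations. We do not claim that the exponents of $d$ are optimal. Indeed, for smooth targets with bounded condition number, \citet{openai} reaches a fixed accuracy with a subpolynomial number of queries, although not by a chain that preserves $\pi$. Acceleration from a cold start is not addressed here.

\appendix

\section{Correctness and proofs of propositions}

\subsection{Proof of Proposition \ref{prop.exact}}
\label{app.exact}

Fix $y$ and $\xi$. The maps $O$, $R$ and $\sigma$ preserve $\Gamma$, they satisfy $O\sigma O=R\sigma R=\sigma$, and the last two leave $W$ unchanged. If $s'$ is the successor of $s$ under the label $a\in\{\sQ,\sM,\sB\}$, then
\begin{equation}\label{eq.balance}
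e^{-W(s)}\beta_a(s)=e^{-W(s')}\beta_a(\sigma s').
\end{equation}
For $a=\sQ$, both sides equal $\exp[-\{\lambda+W(s)+W(s')\}/2]$. The same identity holds with $\alpha$ in place of $\beta_a$, both sides being $e^{-W(s)}\wedge e^{-W(s')}$, and this gives the case $a=\sM$. The case $a=\sB$ holds because $\sigma R$ is an involution. By a change of variables, one step of the fine chain therefore sends $\pitil$ to the measure with density $(\alpha+\beta_\sB+\beta_\sF)\circ\sigma=1$ with respect to $\pitil$. So the fine chain preserves $\pitil$.

A Search has outcome $l$ exactly when $\Lambda_i\le H$ for the indices $i\le l$ of $\mathcal I(k,l)$ and $\Lambda_i>H$ for the others. Suppose that $\Lambda$ is non-decreasing on $\mathcal I(k,l)$, so that $\Lambda_l\ge\Lambda_0=0$. Then this outcome has probability $e^{-\Lambda_k}$ if $l=k$. If $l<k$, both $l$ and $l+1$ are inspected, and it has probability
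\[
e^{-\Lambda_l}-e^{-\Lambda_{l+1}}=e^{-\Lambda_l}\{1-\beta_\sQ(O^ls)\}.
\]
By \eqref{eq.telescope}, a certified path is therefore generated from its initial state with probability
\begin{equation}\label{eq.pathprob}
\beta(\Xi)=\prod_{j=1}^N\beta_{a_j}(s_{j-1}),
\end{equation}
whatever the values of $U$ at the points that were skipped.

The states of $\Xi^\dagger$ are $\sigma s_N,\dots,\sigma s_0$, so \eqref{eq.balance} gives $e^{-W(s_0)}\beta(\Xi)=e^{-W(s_N)}\beta(\Xi^\dagger)$. For fixed labels, the map $s_0\mapsto\sigma s_N$ preserves $\Gamma$. The acceptance condition is symmetric in $\Xi$ and $\Xi^\dagger$. Hence, when $s_0\sim\pitil$, the law of the path restricted to acceptance is invariant under reversal, and the law of $(\bar z_0,\bar z_N)$ restricted to acceptance is symmetric. Rejections contribute only to the diagonal. Since $\xi$ is drawn independently of $x$ given $y$, averaging over $\xi$ shows that the Half-Turn is $\nu_y$-reversible. Each direction involves at most $4p+1$ searches, of $\mathcal O(\log2N)$ evaluations each, and each event needs $\mathcal O(1)$ more.

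Now work in $L^2$ of the joint law of $(X,Y)$. Let $\Pi_X$ and $\Pi_Y$ be the conditional expectations given $X$ and $Y$, and identify $L^2(\pi)$ with the range of $\Pi_X$. Let $A$ be the Markov operator of the Half-Turn and let $Sf(x,y)=f(x,2x-y)$. Both are self-adjoint contractions, and
\begin{equation}\label{eq.ops}
S^2=I,\qquad S\Pi_X=\Pi_XS=\Pi_X,\qquad A\Pi_Y=\Pi_YA=\Pi_Y.
\end{equation}
With $V=AS$, the Trajectory update has the kernel
\[
\mathsf P_{\mathrm{tr}}=\sum_{k\ge0}q(1-q)^k\,\Pi_XV^k\Pi_X.
\]
This is self-adjoint because $(V^k)^*=SV^kS$. The Independence Update is $\nu_y$-reversible for each $y$, so its kernel $\mathsf P_{\mathrm{ind}}$ on $L^2(\pi)$ is self-adjoint too. It has a component with a positive density, which gives irreducibility of $\mathsf P=(\mathsf P_{\mathrm{tr}}+\mathsf P_{\mathrm{ind}})/2$. \qed

\subsection{Two lemmas on the conditional law}

Replacing $U$ by $U(h\,\cdot)$ replaces $C_P$ by $C_P/h^2$ and leaves A2 and the algorithm unchanged. We therefore take $h=1$ until the end of Appendix \ref{app.main}. We assume A1 and A2, and that $p$ exceeds a large universal constant.

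We use three standard facts. If $\mu$ has a log-concave density with respect to a Gaussian law with identity covariance, as $\nu_y$ does, then it satisfies the Poincar\'e and logarithmic Sobolev inequalities with constant one \citep{bl}. In particular its covariance is at most $I_d$. Next, for such $\mu$, locally Lipschitz $f$ and $k\ge2$,
\begin{equation}\label{eq.moments}
\|f-\mu(f)\|_{L^k(\mu)}\le\sqrt k\,\big\||\nabla f|\big\|_{L^k(\mu)}
\end{equation}
\citep{aida}. Finally, if $\gamma$ is Gaussian with identity covariance and $f$ has median zero under $\gamma$, then $\gamma(|f|)\le C\gamma(|\nabla f|)$, by Gaussian isoperimetry \citep{bgl}.

Call $y$ \emph{good} if $\||\nabla U-\nabla U(y)|\|_{L^p(\nu_y)}\le ec_0/\sqrt p$. By A2 and Markov's inequality, $Y$ is good with probability at least $1-e^{-p}$. Fix a good $y$, and drop it from the notation $\nu,\gamma,r,\Sigma$. The function $\varrho=-\log r$ is convex, with $\nabla\varrho=\nabla U-\nabla U(y)$. Put $\varrho_0=1/100$ and
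\[
\cG=\{x:\ |\varrho(x)|\le\varrho_0,\ |\nabla\varrho(x)|\le1/2\}.
\]

\begin{lemma}\label{lem.compare}
If $c_0$ is small enough, then $\nu(\cG^c)\le2e^{-p}$ and $\gamma(\cG^c)\le Ce^{-p/2}$.
\end{lemma}

\begin{proof}
The logarithmic Sobolev inequality for $\gamma$ gives $0\le-\nu(\varrho)\le\nu(|\nabla\varrho|^2)/2$. With \eqref{eq.moments}, this yields $\|\varrho\|_{L^p(\nu)}\le ec_0+e^2c_0^2/2\le\varrho_0/(2e)$. Markov's inequality gives $\nu(|\varrho|>\varrho_0/2)\le e^{-p}$ and $\nu(|\nabla\varrho|>1/2)\le e^{-p}$, which proves the first claim.

On $\{\varrho\le\varrho_0\}$ we have $\gamma\le2\nu$, so it remains to bound $\gamma(\varrho>\varrho_0)$. The function $f=(e^{-\varrho_0/2}-r)_+$ vanishes on $\{|\varrho|\le\varrho_0/2\}$, a set of $\gamma$-measure at least $e^{-\varrho_0/2}(1-e^{-p})>1/2$. Also $f\ge c$ on $\{\varrho>\varrho_0\}$. Therefore
\[
\gamma(\varrho>\varrho_0)\le C\gamma(|\nabla f|)=C\nu(|\nabla\varrho|;\,\varrho>\varrho_0/2)\le Ce^{-p/2},
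\]
by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem.var}
For every unit vector $\zeta$, we have $\Var_\nu\bra{\zeta,\nabla U}\le1-\bra{\zeta,\Sigma\zeta}+Ce^{-p/2}$.
\end{lemma}

\begin{proof}
We compare $\nu$ with a measure that is close to it but whose convex potential is four times as steep. Let
\[
\widetilde\nu\propto\exp\{-3(\varrho+\varrho_0)_+\}\,\nu .
\]
Its density with respect to $\gamma$ is proportional to $e^{-\widetilde\varrho}$, where $\widetilde\varrho=\varrho+3(\varrho+\varrho_0)_+$ is convex. The exponential factor is at most $1$ everywhere and at least $0.94$ on $\cG$. By Lemma \ref{lem.compare}, $\widetilde\nu\le\nu/0.9$ everywhere and $\widetilde\nu\ge0.9\,\nu$ on $\cG$.

Write $u=\partial_\zeta\varrho$, $\widetilde u=\partial_\zeta\widetilde\varrho$ and $t(x)=\bra{\zeta,x-y+\nabla U(y)}$. Almost everywhere, $\widetilde u=4u$ on $\{\varrho\ge-\varrho_0\}$ and $\widetilde u=u$ elsewhere. The Lebesgue densities $f$ and $\widetilde f$ of $\nu$ and $\widetilde\nu$ are locally Lipschitz, with $\partial_\zeta f=-(u+t)f$ and $\partial_\zeta\widetilde f=-(\widetilde u+t)\widetilde f$. Both $u$ and $t$ have norm at most $C$ in $L^4(\nu)$: for $u$ because $y$ is good, and for $t$ by \eqref{eq.moments} and $\nu(t)=-\nu(u)$. The following integrations by parts are thus justified by a smooth cut-off.

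First, $\nu(u+t)=0$ and $\nu\{t(u+t)\}=1$, so that
\[
\Cov_\nu(t,u)=1-\bra{\zeta,\Sigma\zeta}=:\delta .
\]
In the same way, $\widetilde\nu(\widetilde u+t)=0$ and $\Cov_{\widetilde\nu}(t,\widetilde u)=1-\Var_{\widetilde\nu}(t)\ge0$. Second, by convexity the distributional derivative $\partial_\zeta u$ is a non-negative Radon measure. Hence
\[
\widetilde\nu\{u(\widetilde u+t)\}=\int\widetilde f\,\md(\partial_\zeta u)\le\frac1{0.9}\int f\,\md(\partial_\zeta u)=\frac{\nu\{u(u+t)\}}{0.9}=\frac{\Var_\nu(u)+\delta}{0.9}.
\]
Since $\widetilde u=4u$ outside a set of $\nu$-measure at most $2e^{-p}$, the Cauchy--Schwarz inequality gives
\[
\Var_{\widetilde\nu}(\widetilde u)\le\widetilde\nu\{\widetilde u(\widetilde u+t)\}\le4.5\{\Var_\nu(u)+\delta\}+Ce^{-p/2}.
\]
In the other direction,
\[
\Var_{\widetilde\nu}(\widetilde u)\ge0.9\,\nu\big[\{4u-\widetilde\nu(\widetilde u)\}^2;\cG\big]\ge14.4\Var_\nu(u)-Ce^{-p/2}.
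\]
The two bounds imply $\Var_\nu(u)\le\delta+Ce^{-p/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.half}}

Fix a good $y$. By Lemma \ref{lem.compare}, the reference point lies in $\cG$ except with probability $Ce^{-p/2}$. Until the last step, we condition on such a point $\xi$.

\paragraph{Step 1: Gaussian comparison.}
Let $\mathcal D=\{s:x_\star+\bar z\in\cG\}$. On $\mathcal D$ we have $1\le|g|^2\le2$. Let $\Gamma'$ be defined like $\pitil$, but with $x_\star+\bar z\sim\gamma$. It is the translate of $\Gamma$ by a vector of squared length $|F-\nabla U(y)|^2+1\le2$, and $\pitil\le2\Gamma'$ on $\mathcal D$. Applying the Cauchy--Schwarz inequality in both directions, we get, for $f\ge0$,
\begin{equation}\label{eq.change}
\pitil(f;\mathcal D)\le C\,\Gamma(f^2)^{1/2},\qquad \Gamma(\mathcal D^c)\le C\gamma(\cG^c)^{1/2}\le Ce^{-p/4}.
\end{equation}

Call $s$ \emph{calm} if $s\in\mathcal D$, $|\bra{v,g(z)}|\le p/8$ and $|z|\le\sqrt{d+1}+p$. This property is invariant under $\sigma$, and $\Gamma(\text{not calm})\le Ce^{-p/4}$ by Gaussian tail bounds. The linear approximation to $\Delta$ is
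\[
\ell(s)=\bra{v,g(z)}\sin\tau-\bra{z,g(z)}(1-\cos\tau).
\]
At a calm state, $|\ell|\le\tau p/8+\tau^2(\sqrt{d+1}+p)\le\lambda$, because $N\ge C\sqrt d$ when $C_0$ is large. Since $g$ is a subgradient of the convex function $W$,
\begin{equation}\label{eq.sandwich}
\ell(s)\le\Delta(s)\le-\ell(\sigma Os).
\end{equation}
So every state of the set $\mathcal C=\{s:\ s\text{ and }Os\text{ are calm}\}$ is tame.

Call $s$ \emph{safe} if $O^is$ is calm for all $|i|\le N$. Safety is invariant under $\sigma$. A safe state is tame, and every Search from it passes the monotonicity test, because $\Lambda_{i+1}-\Lambda_i=\{\lambda+\Delta(O^is)\}/2\ge0$. As $O$ preserves $\Gamma$, a union bound and \eqref{eq.change} give
\begin{equation}\label{eq.safe}
\pitil(\text{not safe})\le2e^{-p}+CN^{1/2}e^{-p/8}.
\end{equation}

\paragraph{Step 2: flips.}
We have $\beta_\sF(s)=\{\alpha(\sigma Rs)-\alpha(s)\}_+$, and $\alpha$ is a non-increasing $1$-Lipschitz function of $\Delta$. The reflection is such that $\ell(\sigma Rs)=\ell(s)$. Hence \eqref{eq.sandwich} gives
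\[
\beta_\sF(s)\le\Theta(s):=-\ell(\sigma Os)-\ell(s),
\]
and $0\le\Theta\le2\lambda$ on $\mathcal C$. The map $\sigma O$ preserves both $\Gamma$ and $\mathcal C$, so
\[
\Gamma(\Theta;\mathcal C)=-2\Gamma(\ell;\mathcal C)\le-2\Gamma(\ell;\text{calm})+2\lambda\,\Gamma(\text{not calm}).
\]
The first term of $\ell$ is odd in $v$ and integrates to zero over the calm states. The second contributes at most $C\tau^2\sqrt d$. As $pe^{-p/4}\le C/N$, we obtain $\Gamma(\Theta;\mathcal C)\le C\sqrt d/N^2$. Using \eqref{eq.change} and $\Theta^2\le2\lambda\Theta$,
\begin{equation}\label{eq.flip}
\pitil(\beta_\sF;\mathcal C)\le Cp^{1/2}d^{1/4}N^{-3/2}.
\end{equation}

\paragraph{Step 3: acceptance.}
Run the fine chain for $N$ steps from $s_0\sim\pitil$, so that every $s_j$ has law $\pitil$. At tame states, label its rotations $\sQ$ or $\sM$ according to \eqref{eq.split}. Let $\mathcal A$ be the event that $s_0,\dots,s_N$ are all safe, that there is no flip, and that there are at most $4p$ events.

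At a tame state, an event has conditional probability at most $\lambda$, and $N\lambda=p$. By an exponential moment bound, more than $4p$ events start from tame states with probability at most $e^{(e-1)p-4p}\le e^{-p}$. With \eqref{eq.safe} and \eqref{eq.flip}, and for $C_0$ large,
\[
\PP(\mathcal A^c)\le CN^{3/2}e^{-p/8}+Cp^{1/2}d^{1/4}N^{-1/2}+e^{-p}\le Ce^{-p/300}.
\]
A path in $\mathcal A$ is certified, and so is its reversal. By \eqref{eq.pathprob}, it has the same probability under the Half-Turn as under the fine chain. We can thus couple the two so that, on $\mathcal A$, the Half-Turn generates and accepts the path of the fine chain. This proves the bound on the rejection probability.

\paragraph{Step 4: displacement.}
Write $\bar v$ and $\bar g$ for the first $d$ components of $v$ and $g$, and let
\[
\Phi_j=e^{\mathrm ij\tau}\big(\bra{\zeta,\bar z_j}+\mathrm i\bra{\zeta,\bar v_j}\big).
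\]
The map $O$ multiplies $z+\mathrm iv$ by $e^{-\mathrm i\tau}$, so $\Phi$ is unchanged by a rotation step. Because $|g|\ge1$, a bounce from $s$ changes it by at most
\[
J(s)=\tau|\bra{\zeta,\bar z}|+\tau|\bra{\zeta,\bar v}|+2|\bra{v,g}|\,|\bra{\zeta,\bar g}|.
\]
Since $N\tau=\varpi$, the real part of $\Phi_0-\Phi_N$ is $\bra{\zeta,\bar z_0+\bar z_N}$. On $\mathcal A$ there are at most $4p$ bounces, and $\beta_\sB\le\lambda$ at tame states. The Cauchy--Schwarz inequality and stationarity give
\begin{align*}
\EE\big[\bra{\zeta,\bar z_0+\bar z_N}^2;\mathcal A\big]
&\le4p\,N\lambda\,\pitil(J^2;\mathcal D)\\
&\le Cp^2\big\{\tau^2+\nu\big(\bra{\zeta,\nabla U-F}^2\big)\big\}.
\end{align*}
Here we integrated over $v$, used $|g|^2\le2$ on $\mathcal D$, and noted that $\bar z$ has covariance at most $I_d$ and mean $F-\nu(\nabla U)$, which has norm at most $C$.

Integration by parts gives $m_y=y-\nu(\nabla U)$. So, on $\mathcal A$,
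\[
X+X'-2m_y=\bar z_0+\bar z_N-2\{F-\nu(\nabla U)\}.
\]
We now average over $\xi\in\cG$. There $\gamma\le2\nu$, so the average of $\bra{\zeta,F-\nu(\nabla U)}^2$ is at most $2\Var_\nu\bra{\zeta,\nabla U}$. Therefore
\[
\EE\big[\bra{\zeta,X+X'-2m_y}^2;\ \xi\in\cG,\ \mathcal A\big]\le Cp^2\big(\tau^2+\Var_\nu\bra{\zeta,\nabla U}\big).
\]
The complementary event has probability at most $Ce^{-p/300}$. Both $X$ and $X'$ have law $\nu$, so by \eqref{eq.moments} with $k=4$ and the Cauchy--Schwarz inequality, that event contributes at most $Ce^{-p/600}$. Lemma \ref{lem.var} now gives \eqref{eq.defect}. \qed

\section{Accelerated mixing}

\subsection{Proof of Theorem \ref{thm.main}}
\label{app.main}

We keep $h=1$ and the operators of Appendix \ref{app.exact}. Norms and inner products of functions refer to $L^2$ of the law of $(X,Y)$. We write $\Var_y$ and $\Cov_y$ for moments under $\nu_y$, and put $\eta=e^{-p/600}$. On $L^2(\pi)$, let
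\[
T=\Pi_X\Pi_Y\Pi_X,\qquad D=I-T.
\]
Thus $T$ is the kernel of the proximal sampler, $0\le T\le I$, and $\bra{w,Dw}=\|w-\Pi_Yw\|^2=\EE\Var_Y(w)$. For bounded $w$, differentiation under the integral gives
\begin{equation}\label{eq.grad}
\nabla(\Pi_Yw)(y)=\Cov_y(w,X),\qquad |\Cov_y(w,X)|^2\le\Var_y(w),
\end{equation}
where the inequality uses $\Sigma_y\preceq I_d$. The law of $Y$ has Poincar\'e constant at most $C_P+1$. So for centred $w$, as in \citet{ccsw},
\begin{equation}\label{eq.gap}
\|w\|^2=\|\Pi_Yw\|^2+\bra{w,Dw}\le(C_P+2)\bra{w,Dw}\le n\bra{w,Dw}.
\end{equation}

The next lemma is a discrete substitute for Bochner's inequality. The functions $\phi$ and $\chi$ in it have norm at most $\bra{\psi,D\psi}^{1/2}$, while the errors are controlled by $\|D\psi\|$, which is much smaller when $\psi$ varies slowly.

\begin{lemma}\label{lem.bochner}
For a bounded function $\psi$ of $x$, let $u=\Pi_Y\psi$, $\phi=\psi-u$ and $\chi=u-\Pi_Xu$. Then
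\[
\|(I+A)\phi\|^2\le Cp^2\|D\psi\|^2+C\eta\|\psi\|_\infty^2,\qquad \|(I+S)\chi\|\le2\|D\psi\|.
\]
\end{lemma}

\begin{proof}
Let $b(y)=\nabla u(y)=\Cov_y(\psi,X)$. Expanding the variance gives the identity
\[
\Var_y(\psi-\bra{b,X})+\bra{b,(I_d-\Sigma_y)b}=\Var_y(\psi)-|b|^2,
\]
in which both terms on the left are non-negative. The Gaussian Poincar\'e inequality, conditional on $X$, gives $\EE|b(Y)|^2\ge\|u\|^2-\|T\psi\|^2$. Since $\|u\|^2=\bra{\psi,T\psi}$, it follows that
\begin{equation}\label{eq.bochner}
\EE\big[\Var_Y(\psi-\bra{b,X})+\bra{b,(I_d-\Sigma_Y)b}\big]\le\|\psi\|^2-2\bra{\psi,T\psi}+\|T\psi\|^2=\|D\psi\|^2.
\end{equation}
For good $y$, write $\phi$ as $\bra{b,x-m_y}$ plus a remainder, whose squared norm in $L^2(\nu_y)$ is $\Var_y(\psi-\bra{b,X})$. Apply $\|I+A\|\le2$ to the remainder, and Jensen's inequality and \eqref{eq.defect} to the linear part. This gives
\[
\|(I+A)\phi\|_{L^2(\nu_y)}^2\le8\Var_y(\psi-\bra{b,X})+Cp^2\bra{b,(I_d-\Sigma_y)b}+C\eta|b|^2 .
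\]
Here $|b|\le\|\psi\|_\infty$ by \eqref{eq.grad}. For the other values of $y$, which have probability at most $e^{-p}$, use $|(I+A)\phi|\le4\|\psi\|_\infty$. Integrating over $y$ and using \eqref{eq.bochner} proves the first claim.

For the second, let $u_1=\Pi_Xu$. Then $\nabla u_1(x)=\EE\{u(x+Z)Z\}$, so $\bra{\nabla u_1(X),Z}$ is the conditional orthogonal projection of $\chi$ on the linear functions of $Z=Y-X$. The Poincar\'e inequality for $\nu_y$ gives $\EE|\nabla u_1(X)|^2\ge\|u_1\|^2-\|\Pi_Yu_1\|^2$. Hence
\begin{align*}
\|\chi-\bra{\nabla u_1,Z}\|^2&=\|u\|^2-\|u_1\|^2-\EE|\nabla u_1|^2\\
&\le\|u\|^2-2\|u_1\|^2+\|\Pi_Yu_1\|^2=\|u-\Pi_Yu_1\|^2=\|\Pi_YD\psi\|^2 .
\end{align*}
Since $S$ changes the sign of $Z$, the operator $I+S$ annihilates $\bra{\nabla u_1,Z}$, and the claim follows.
\end{proof}

Let $\cE$, $\cE_{\mathrm{tr}}$ and $\cE_{\mathrm{ind}}$ be the Dirichlet forms of $\mathsf P$, $\mathsf P_{\mathrm{tr}}$ and $\mathsf P_{\mathrm{ind}}$; for example, $\cE(w)=\bra{w,(I-\mathsf P)w}$. We prove a weak Poincar\'e inequality, in the sense of \citet{alpw}. The idea of testing the dynamics against a solution of the Poisson equation for the diffusive chain comes from variational hypocoercivity \citep{luwang,eberle}.

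\begin{lemma}\label{lem.wpi}
The operator $\mathsf P_{\mathrm{tr}}$ is positive semi-definite, and every bounded centred function $w$ of $x$ satisfies
\[
\|w\|^2\le Cp^2\cE(w)+Cn^2\eta\|w\|_\infty^2 .
\]
\end{lemma}

\begin{proof}
Let $f=\sum_{k\ge0}q(1-q)^kV^kw$. Then $\|f\|\le\|w\|$, $\bra{w,f}=\bra{w,\mathsf P_{\mathrm{tr}}w}$ and $qw=f-(1-q)Vf$. The last identity gives $\bra{w,f}\ge\|f\|^2$, which proves positivity. It also gives $(1-q)(f-Vf)=q(w-f)$. As $q/(1-q)\le n^{-1/2}$, we obtain
\begin{equation}\label{eq.resolvent}
\|w-f\|^2\le2\cE_{\mathrm{tr}}(w),\qquad \|(V-I)f\|\le n^{-1/2}\|w-f\|.
\end{equation}

For good $y$, the Dirichlet form of the Independence Update under $\nu_y$ is
\[
\frac12\iint\{w(x)-w(x')\}^2\min\{r_y(x)^{-1},r_y(x')^{-1}\}\,\nu_y(\md x)\nu_y(\md x').
\]
The minimum is at least $1/2$ on $\cG\times\cG$. By Lemma \ref{lem.compare}, and since $Y$ is good with probability at least $1-e^{-p}$,
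\begin{equation}\label{eq.ind}
\bra{w,Dw}\le2\cE_{\mathrm{ind}}(w)+Ce^{-p}\|w\|_\infty^2 .
\end{equation}

We may assume that $\|w\|^2>n^2\eta\|w\|_\infty^2$, since otherwise there is nothing to prove. Apply Lemma \ref{lem.bochner} to $\psi=\sum_{k<n}T^kw$, for which $D\psi=w-T^nw$. By \eqref{eq.gap}, $0\le T\le1-1/n$ on centred functions, so
\[
2\bra{w,D\psi}\ge\|w\|^2,\qquad \|D\psi\|\le\|w\|,\qquad \|\phi\|^2=\bra{\psi,D\psi}\le n\|w\|^2,\qquad \|\psi\|_\infty\le n\|w\|_\infty .
\]
The errors $\rho_A=(I+A)\phi$ and $\rho_S=(I+S)\chi$ therefore satisfy $\|\rho_A\|\le Cp\|w\|$ and $\|\rho_S\|\le2\|w\|$. Moreover $\Pi_Y\rho_A=0$ and $\Pi_X\rho_S=0$, by \eqref{eq.ops}.

Since $\phi=D\psi-\chi$ and $S$ fixes $D\psi$, we have $S\phi=2D\psi-\phi-\rho_S$. Using $V^*\phi=SA\phi=-S\phi+S\rho_A$, we arrive at
\begin{equation}\label{eq.key}
(V^*-I)\phi=-2D\psi+\rho_S+S\rho_A .
\end{equation}
In particular, $\|(V^*-I)\phi\|\le Cp\|w\|$. Take the inner product of \eqref{eq.key} with $w$. As $Sw=w$, $\Pi_X\rho_S=0$ and $\Pi_Y\rho_A=0$,
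\[
2\bra{w,D\psi}=\bra{w-\Pi_Yw,\rho_A}-\bra{w-f,(V^*-I)\phi}-\bra{(V-I)f,\phi}.
\]
By \eqref{eq.resolvent} and the bounds above,
\[
\|w\|^2\le Cp\|w\|\big\{\bra{w,Dw}^{1/2}+\cE_{\mathrm{tr}}(w)^{1/2}\big\}.
\]
Divide by $\|w\|$, square, and use \eqref{eq.ind} together with $p^2e^{-p}\le C\eta$.
\end{proof}

We can now prove the theorem. Since $\mathsf P_{\mathrm{tr}}\ge0$ and $\mathsf P_{\mathrm{ind}}\ge-I$, we have $\mathsf P\ge-I/2$, and so $I-\mathsf P^2\ge(I-\mathsf P)/2$. For a Borel set $B$, let $w_t=\mathsf P^t\{1_B-\pi(B)\}$, which is centred and bounded by one. By Lemma \ref{lem.wpi},
\[
\|w_{t+1}\|^2\le\|w_t\|^2-\tfrac12\cE(w_t)\le\|w_t\|^2-\frac c{p^2}\big(\|w_t\|^2-Cn^2\eta\big).
\]
Hence $\|w_t\|^2\le e^{-ct/p^2}+Cn^2\eta$, and
\[
|\mu_0\mathsf P^t(B)-\pi(B)|\le M\|w_t\|\le Me^{-ct/(2p^2)}+CMn\,e^{-p/1200}.
\]
The last term is at most $\epsilon/2$ when $C_0$ is large, and the first is at most $\epsilon/2$ for $t\ge Cp^2\log(2M/\epsilon)$. An iteration makes at most $1/q=2\sqrt n$ Half-Turns in expectation, and each costs $\mathcal O(p^2)$ evaluations by Proposition \ref{prop.exact}. \qed

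\subsection{Proof of Corollary \ref{cor}}

In each case we give a value of $h$ that satisfies A2 and for which $1/h$ grows polynomially in $p$. The condition on $p$ in Theorem \ref{thm.main} can then be met by a $p$ that is logarithmic in the problem parameters. Below, $\|\cdot\|_k$ is the $L^k$ norm of a random variable. We use $\||Z|\|_k\le\sqrt d+\sqrt k$, which follows from \eqref{eq.moments}.

\emph{(i)} We have $\omega_p(h)\le Lh^\theta(\sqrt d+\sqrt p)^\theta$. So A2 holds for
\[
h=c\,\{L\sqrt p\,(d+p)^{\theta/2}\}^{-1/(1+\theta)}.
\]

\emph{(ii)} Consider $U$ as a function of $x_i$ alone. Within distance $L^{-1/2}$ of its minimizer, it exceeds its minimum by at most $1/2+2bL^{-1/2}\le5/2$. The conditional density of $X_i$ given the other coordinates is therefore at most $C\sqrt L$. It follows that, given $(X_j,Z_j)_{j\ne i}$, the event $|X_i|\le h|Z_i|$ has probability at most $Ch\sqrt L$.

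Let $n_0$ be the number of indices for which this event occurs. Successive conditioning gives $\EE e^{n_0}\le\exp(Cdh\sqrt L)$, and hence $\|n_0\|_{p/2}\le C(dh\sqrt L+p)$. Only these coordinates can change sign between $X$ and $X+hZ$, so
\[
\omega_p(h)\le Lh(\sqrt d+\sqrt p)+C\sqrt L\,(dh\sqrt L+p)^{1/2}.
\]
Thus A2 holds for $h=c/(p\,d^{1/3}\sqrt L)$.

\emph{(iii)} Put $|x|_\varsigma^2=\sum_ix_i^2/\varsigma_i^2$. The Hessian of $U$ has operator norm at most $3|x|_\varsigma^2$. Under $\pi$, the variable $U(X)$ has a Gamma law with shape $d/4$, so $\||X|_\varsigma^2\|_{2p}\le C\sqrt{d+p}$. Take $h=c\,p^{-1/4}(d+p)^{-1/2}$. By H\"older's inequality,
\[
\omega_p(h)\le Ch\,\big\||Z|\big\|_{2p}\,\big\||X|_\varsigma^2+h^2|Z|^2\big\|_{2p}\le Ch(d+p),
\]
so A2 holds. A spherically symmetric log-concave law has Poincar\'e constant at most $C\EE|X|^2/d$ \citep{bobkov}. Rescaling the coordinates gives $C_P\le C\varsigma^2d^{-1/2}$, and so $\sqrt{C_P}/h=\Otil(\varsigma\,d^{1/4})$. \qed

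\end{document}
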